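\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\def\bB{\mathbb{B}}
\def\bL{\mathbb{L}}
\def\bM{\mathbb{M}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bT{\mathbb{T}}
\def\bV{\mathbb{V}}
\def\bZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\hO{\widehat{\mathcal{O}}}
\def\tO{\widetilde{\mathcal{O}}}
\def\tA{\widetilde{A}}
\def\dR{\mathrm{dR}}
\def\FF{\mathrm{FF}}
\def\et{\mathrm{\acute{e}t}}
\def\proet{\mathrm{pro\acute{e}t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}

\title{$p$-adic local systems on a simply connected variety}
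\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a complete algebraically closed extension of $\bQ_p$, without non-trivial finite \'etale covers. Its analytification may still carry non-constant $\bQ_p$-local systems, such as the Gross--Hopkins local system on the projective line. We show that all of them come from period maps: they are the families of trivial modifications, at one point, of a fixed vector bundle on the Fargues--Fontaine curve. In rank two, every non-constant local system is a pull-back of the Gross--Hopkins one. No arithmetic, de Rham, smallness or nilpotence hypothesis is made. The main tool is a Riemann--Hilbert correspondence for arbitrary $\bB_{\dR}^+$-local systems on a smooth projective variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
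Let $C$ be a complete algebraically closed extension of $\bQ_p$ and $X$ a connected smooth projective variety over $C$. We call $X$ \textit{simply connected} if its finite \'etale covers are split. By a theorem of Grothendieck and Malcev \cite{Gro70}, every vector bundle with an integrable connection on such a variety is trivial. The analogous statement for $\bQ_p$-local systems on the analytification of $X$ is false, because a local system need not contain a $\bZ_p$-lattice. Indeed, de Jong \cite{deJ95} deduced from the period map of Gross and Hopkins \cite{GH94} a local system $\bL_{\rm GH}$ of rank two on $\bP^1_C$ with monodromy group ${\rm SL}_2(\bQ_p)$. This leaves the problem of finding all $\bQ_p$-local systems on a simply connected variety, that is, all $p$-adic representations of its de Jong fundamental group. We know of no published answer, even for $\bP^1_C$. In this paper, we solve the problem in every rank and every dimension.

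\subsection{}\label{Period}
Let $\FF$ be the Fargues--Fontaine curve of the tilt $C^\flat$ and $\infty\in\FF$ the point defined by $C$. For a vector bundle $\cE$ on $\FF$, the $B_{\dR}^+$-Grassmannian $\Gr_{\cE}$ classifies the modifications of $\cE$ at $\infty$. The modifications which are trivial vector bundles form the \textit{admissible locus} $\Gr_{\cE}^{\rm adm}$, and their global sections form a universal $\bQ_p$-local system on it \cite{KL15, SW20}. For instance, the subsheaves of $\cO(1/2)$ of colength one at $\infty$ are all trivial. They are parametrized by $\bP^1_C$, and the resulting local system is $\bL_{\rm GH}$ \cite{SW13}. Our main result says that there are no other constructions.

\begin{thm}[{Theorem \ref{Main}}]\label{Intro-Main}
Assume that $X$ is simply connected, and let $\bL$ be a $\bQ_p$-local system on $X$. Then there exist a vector bundle $\cE$ on $\FF$ and a morphism of v-sheaves
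\begin{equation}
X^{\diamond}\to \Gr_{\cE}^{\rm adm}
\end{equation}
along which the universal local system pulls back to $\bL$.
\end{thm}

\noindent These morphisms have an algebraic description, which turns the theorem into an equivalence of categories (\ref{Classification}). In rank two, the answer is explicit.

\begin{cor}[{Corollary \ref{Rank-two}}]\label{Intro-Rank-two}
If $X$ is simply connected, every non-constant $\bQ_p$-local system of rank two on $X$ is isomorphic to $f^*\bL_{\rm GH}$ for a non-constant morphism $f:X\to\bP^1_C$.
\end{cor}

\subsection{}
To apply the theorem of Grothendieck and Malcev, one has to attach a connection to $\bL$. When $X$ and $\bL$ are defined over a finite extension of $\bQ_p$, this was done by Liu and Zhu \cite{LZ17}. They use the arithmetic Galois action to show that the Higgs field of $\bL$ is nilpotent. Over $C$ there is no such action, and the Higgs field has a \textit{spectral variety} $\Sigma\subset T^*X$, finite over $X$. Since simply connected varieties can have many symmetric differentials, it is not clear a priori that $\Sigma$ is the zero section.

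Let $t$ be Fontaine's uniformizer of $B_{\dR}^+$. Modulo $t$, the required construction is the $p$-adic Simpson correspondence. It is due to Faltings \cite{Fal05} for curves and for small objects (see also \cite{AGT16}), and to Heuer \cite{Heu25} in general. The extensions to $B_{\dR}^+$ that we know of either assume that the Higgs field is nilpotent or small \cite{LZ17, LMNQ24} or, as in work of J.~Yu, hold after \'etale sheafification of the moduli. We prove a global statement with no restriction on the Higgs field. Here $X$ need not be simply connected, and $\cX$ is the lift of $X$ to $B_{\dR}^+$ fixed in \ref{Lift}.

\begin{thm}[{Theorem \ref{RH}}]\label{Intro-RH}
Let $\Sigma\subset T^*X$ be a reduced closed subscheme, finite over $X$. There is an equivalence, preserving ranks and spectral varieties, between the integrable $t$-connections on $\cX$ and the $\bB_{\dR}^+$-local systems on $X$ whose spectral varieties are contained in $\Sigma$.
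\end{thm}

\noindent The equivalence depends on choices, and we do not claim that it respects tensor products.

\subsection{}
The obstacle to \ref{Intro-RH} is that the Taylor series $\exp(u\cdot\nabla)$ of a $t$-connection diverges. We observe that a polynomial in $\nabla$ acts only through the restriction of its symbol to the formal neighborhood of $\Sigma$. Hence the Taylor series acquires a meaning as soon as one chooses a branch of the exponential of its symbol along $\Sigma$ (\ref{Taylor}). The branches are then chosen coherently by lifting an additive torsor on $\Sigma$ through the logarithm. This last idea is Heuer's \cite{Heu25}, and goes back to Faltings for curves.

If $X$ is simply connected, \ref{Intro-RH} shows that $\bL\otimes\bB_{\dR}$ is constant. A finiteness theorem of Ansch\"utz, Le Bras and Mann \cite{ALBM24} spreads its sections from the formal neighborhood of $\infty$ to $\FF$. It remains to see that they form a basis at every point other than $\infty$. We do this with a $q$-difference computation of the kind found in \cite{BMS18}, and with an identity principle which rests on the subharmonicity of norms on Berkovich curves.

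\subsection{}
Section \ref{Notations} fixes the notation and recalls the local theory. The Taylor isomorphisms are constructed in \S\ref{Section-Taylor} and used in \S\ref{Section-RH} to prove \ref{Intro-RH}. Section \ref{Section-Untilts} studies the fibers at the points other than $\infty$. Theorem \ref{Intro-Main} and its corollaries are proved in \S\ref{Section-Main}.

\section{Notations and Conventions}\label{Notations}

\subsection{}
We fix a compatible system $\epsilon\in C^\flat$ of primitive $p$-power roots of unity, and put $B=B_{\dR}^+(C)$ and $t=\log[\epsilon]$. An element of a Banach $\bQ_p$-algebra, for instance a bounded operator, is \textit{small} if its spectral radius is less than $\rho=|p|^{1/(p-1)}$. The maps $x\mapsto\exp(x)-1$ and $x\mapsto\log(1+x)$ are inverse bijections on small elements. The spectral radius does not change modulo a closed nilpotent ideal. An operator preserving a finite filtration by closed subspaces is small if it is small on the graded pieces.

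\subsection{}\label{Sites}
Throughout, $X$ is connected, smooth and projective of dimension $d$ over $C$. We use the same letter for a variety and its analytification. We denote by $\hO$ the completed structure sheaf on $X_{\proet}$ and put $\bB=\bB_{\dR}^+$ \cite{Sch13a}. If $W\in X_{\proet}$ is affinoid perfectoid, $\bB(W)$ is $t$-torsion free and $t$-adically complete, $\bB(W)/t^n$ is a Banach $\bQ_p$-algebra, and $\bB(W)/t=\hO(W)$. We have $H^0(X,\hO)=C$, hence $H^0(X,\bB)=B$. A \textit{$\bB$-local system} is a locally free $\bB$-module of finite rank.

We take $\bQ_p$-local systems in the sense of \cite[\S 4]{deJ95}. They correspond to the continuous representations of de Jong's fundamental group, and contain a $\bZ_p$-lattice on a neighborhood of each point of the Berkovich space. We identify them with the locally free $\bQ_p$-modules of finite rank on $X_{\proet}$ \cite[\S 8.4, \S 9.1]{KL15}.

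\subsection{}\label{Lift}
We choose a ring section $C\to B$ of $B\to C$, not required to be continuous, and put $\cX=X\otimes_C B$. The analytification of $\cX\otimes_B B/t^n$ is a nilpotent thickening of $X$. It defines a sheaf $\cO_n$ on $X_{\et}$, and we put $\tO=\varprojlim\cO_n$. A \textit{$t$-connection} on $U\in X_{\et}$ is a locally free $\tO$-module $M$ of finite rank with an integrable $B$-linear map $\nabla:M\to M\otimes\Omega^1_{\cX/B}$ such that $\nabla(fm)=f\nabla m+t\,m\otimes df$. The Higgs bundle $M/t$ is a coherent sheaf on $T^*U$, and its support is the \textit{spectral variety} of $M$.

Rigid GAGA extends to $B/t^n$ by d\'evissage. With Grothendieck's existence theorem, it identifies the $t$-connections on $X$ with the algebraic ones on $\cX$.

\subsection{}\label{Chart}
A \textit{chart} is an affinoid $U\in X_{\et}$ with a morphism to the torus $\bT=\Spa C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ which is a composite of rational embeddings and finite \'etale maps. Adjoining the $p^m$-th roots of the $T_i$ gives $U_m\to U$, which we regard as a chart with coordinates $T_i^{1/p^m}$. The limit $U_\infty$ is affinoid perfectoid and Galois over $U$ with group $\Gamma=\bZ_p^d$. We denote by $\gamma_1,\dots,\gamma_d$ the generators of $\Gamma$ determined by $\epsilon$. Put $A=\cO(U)$ and $R=\hO(U_\infty)$. By \cite[Lemma 4.5]{Sch13a}, there is a decomposition of Banach spaces
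\begin{equation}\label{Decomposition}
R=\widehat{\bigoplus}_{\alpha}\,A\,T^\alpha,\qquad \alpha\in(\bZ[1/p]\cap[0,1))^d .
\end{equation}
A \textit{refinement} of $U$ is a chart obtained from some $U_m$ by rational embeddings and finite \'etale maps.

\begin{lem}\label{Acyclic}
Let $N$ be a finite free $A$-module on which the $\gamma_i$ act by commuting $A$-linear automorphisms, with $\gamma_i-1$ small. Then the Koszul complex of the operators $\gamma_i-1$ on $N\otimes_A(R/A)$ is acyclic.
\end{lem}

\begin{proof}
Write $R/A=\bigoplus_{i=1}^dR^{(i)}$, where $R^{(i)}$ collects the $\alpha$ whose first nonzero coordinate is $\alpha_i$. For such an $\alpha$, the operator $\gamma_i-1$ acts on $NT^\alpha$ as $(\zeta-1)+\zeta(\gamma_i-1)$, where $\zeta\neq1$ is a $p$-power root of unity. As $|\zeta-1|\geq\rho$, the geometric series gives an inverse which is bounded independently of $\alpha$. So $\gamma_i-1$ is invertible on $N\otimes_AR^{(i)}$.
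\end{proof}

\subsection{}\label{Sen}
Let $V$ be a locally free $\hO$-module of finite rank on $U\in X_{\et}$. We use the following two results of the local theory \cite{Fal05}, \cite[\S 4]{Heu25}, \cite{Rod22}.
\begin{itemize}
\item[(a)] There is an \'etale covering of $U$ by charts on which $V|_{U_\infty}=N\otimes_A\hO$ for a finite free $\Gamma$-stable $A$-submodule $N\subset V(U_\infty)$, with all $\gamma_i-1$ small on $N$.
\item[(b)] The operators $\sum_i\log(\gamma_i|_N)\otimes d\log T_i$, extended $\hO$-linearly, are independent of these choices. They glue to a Higgs field on $V$, whose characteristic polynomial has coefficients in $\bigoplus_jH^0(U,{\rm Sym}^j\Omega^1_U)$.
\end{itemize}
Property (a) passes to refinements. The joint eigenvalues of the Higgs field in (b) form a reduced closed subspace of $T^*U$, finite over $U$, and algebraic if $U=X$. If $V=\bM/t$ for a $\bB$-local system $\bM$, we call it the \textit{spectral variety} of $\bM$.

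\section{Taylor's formula beyond the radius of convergence}\label{Section-Taylor}

In this section and the next, $\Sigma\subset T^*X$ is a reduced closed subscheme, finite over $X$. An object is \textit{supported on $\Sigma$} if its spectral variety lies in $\Sigma$.

\subsection{}\label{Lifts}
Let $U\in X_{\et}$ be affinoid, $A=\cO(U)$ and $\tA=\tO(U)$. We assume given a \textit{frame}, that is, a basis $\partial_1,\dots,\partial_d$ of the continuous $B$-derivations of $\tA$ whose members commute. The $\partial_i$ define coordinates $\xi_i$ on the fibers of $T^*U$. Let $I\subset A[\xi]$ be the ideal of $\Sigma_U=\Sigma\times_XU$.

Let $W\to U$ be an affinoid perfectoid object of $X_{\proet}$. A \textit{lift} on $W$ is a continuous $B$-algebra map $s:\tA\to\bB(W)$ which reduces to $A\to\hO(W)$. Lifts extend uniquely along \'etale maps, so this notion does not depend on $U$, and they exist if $U$ is a chart. Two lifts which agree modulo $t^n$ differ modulo $t^{n+1}$ by a derivation $A\to\hO(W)$. By successive approximation, for any lifts $s$ and $s'$ there is thus a unique $u=u(s,s')\in\bB(W)^d$ with
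\begin{equation}\label{Taylor-functions}
s(f)=\sum_\beta\frac{(tu)^\beta}{\beta!}\,s'(\partial^\beta f)\qquad(f\in\tA).
\end{equation}
Since the $\partial_i$ commute, $u(s,s'')=u(s,s')+u(s',s'')$.

\subsection{}\label{Branches}
Put $R_n=\bB(W)/t^n$ and let $J\subset R_n[\xi]$ be the inverse image of $IR_1[\xi]$. It contains a monic polynomial in each $\xi_i$, so $R_n[\xi]/J^k$ is a finite $R_n$-module. Let $S_{n,k}$ be its largest separated quotient for the natural topology. These are Banach algebras, and the maps to $\overline S=S_{1,1}$ are surjective with nilpotent kernel. Put $S=\varprojlim S_{n,k}$. An $R_n$-linear map between finite $R_n$-modules is continuous. In particular, the derivations $\partial_{\xi_i}$ induce continuous maps $S_{n,k+1}\to S_{n,k}$, and act on $S$.

The ring $\overline S$ is the separated quotient of $\cO(\Sigma_U)\otimes_AR_1$. The image $\lambda(s,s')\in\overline S$ of $u\cdot\xi=\sum u_i\xi_i$ is the value of the tautological form on the derivation $(s-s')/t \bmod t$. Neither depends on the frame.

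A \textit{branch} for $(s,s')$ is an element $\overline e\in\overline S$ such that $\overline e-1$ is topologically nilpotent and $\log\overline e=\lambda(s,s')$. It has a unique lifting $e\in S$ with $\log e=u\cdot\xi$. Indeed, if $e_0$ is any lifting to $S_{n,k}$, then $u\cdot\xi-\log e_0$ is nilpotent, and we must take $e=e_0\exp(u\cdot\xi-\log e_0)$. Differentiating the logarithm gives
\begin{equation}\label{Derivative-e}
\partial_{\xi_i}e=u_i\,e .
\end{equation}

\begin{lem}\label{Symbols}
Let $M$ be a free $\tA$-module with a $t$-connection supported on $\Sigma$, and put $D_i=\nabla_{\partial_i}$. For $P=\sum P_\alpha\xi^\alpha\in\tA[\xi]$, put $P(D)=\sum P_\alpha D^\alpha$. Let $\widetilde I\subset\tA[\xi]$ be the inverse image of $I$. Then, for every $n\geq1$, there is an integer $k_n$ such that $P(D)M\subset t^nM$ for all $P\in\widetilde I^{\,k_n}$.
\end{lem}

\begin{proof}
For $n=1$, this is the condition on the support. Leibniz's rule gives
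\begin{equation}\label{Leibniz}
(PQ)(D)=P(D)Q(D)-\sum_{\beta\neq0}\frac{t^{|\beta|}}{\beta!}\big(\partial_\xi^\beta P\cdot\partial^\beta Q\big)(D).
\end{equation}
Let $P\in\widetilde I^{\,k_n+n}$ and $Q\in\widetilde I^{\,k_1}$. Then $P(D)Q(D)M\subset tP(D)M\subset t^{n+1}M$. If $1\leq|\beta|\leq n$, we have $\partial_\xi^\beta P\in\widetilde I^{\,k_n}$, so the term of index $\beta$ maps $M$ into $t^{n+1}M$. So do the terms with $|\beta|>n$. We can therefore take $k_{n+1}=k_n+n+k_1$.
\end{proof}

\subsection{}
We keep the notation of \ref{Symbols}. For a lift $s'$, put $s'^*M=\bB(W)\otimes_{s',\tA}M$. For $P\in R_n[\xi]$ and $m\in M$, put
\begin{equation}
\langle P,m\rangle_{s'}=\sum_\alpha P_\alpha\otimes D^\alpha m\ \in\ s'^*M/t^n .
\end{equation}
The $R_n$-module $J^k$ is generated by $s'(\widetilde I^{\,k})$. By \ref{Symbols}, the map $P\mapsto\langle P,m\rangle_{s'}$ thus factors through $S_{n,k_n}$. In the limit we get a pairing $S\times M\to s'^*M$, which is $\bB(W)$-linear in the first variable. It satisfies
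\begin{equation}\label{Rules}
\langle P,D_im\rangle_{s'}=\langle P\xi_i,m\rangle_{s'},\qquad
\langle P,fm\rangle_{s'}=\sum_\beta\frac{t^{|\beta|}}{\beta!}\,s'(\partial^\beta f)\,\langle\partial_\xi^\beta P,m\rangle_{s'} .
\end{equation}
Indeed, these identities hold for polynomials, and $R_n[\xi]\to S_{n,k}$ is surjective.

\begin{prop}\label{Taylor}
Let $\overline e$ be a branch for $(s,s')$. The formula $b\otimes m\mapsto b\,\langle e,m\rangle_{s'}$ defines a $\bB(W)$-linear isomorphism
\begin{equation}
\tau(\overline e):s^*M\xrightarrow{\sim}s'^*M,
\end{equation}
which is functorial in $M$ and $W$ and independent of the frame. If $\overline e'$ is a branch for $(s',s'')$, then $\tau(\overline e')\circ\tau(\overline e)=\tau(\overline e\,\overline e')$.
\end{prop}

\begin{proof}
By \eqref{Rules}, \eqref{Derivative-e} and \eqref{Taylor-functions}, we have $\langle e,fm\rangle_{s'}=s(f)\langle e,m\rangle_{s'}$. So $\tau(\overline e)$ is well defined, and it is clearly functorial. For a polynomial $P$, the first rule in \eqref{Rules} gives
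\begin{equation}
\tau(\overline e')\big(\langle P,m\rangle_{s'}\big)=\sum_\alpha P_\alpha\langle e',D^\alpha m\rangle_{s''}=\langle Pe',m\rangle_{s''}.
\end{equation}
The outer terms are then equal for every $P\in S$. Taking $P=e$ yields the composition law, because $ee'$ is the lifting of $\overline e\,\overline e'$. For $s=s'$ and $\overline e=1$ we get the identity, so $\tau(\overline e)$ is invertible.

Let $\partial'$ be a second frame, with $\partial'_j=\sum_iL_{ij}\partial_i$. For the rest of the proof, $D'$, $\xi'$, $u'$, $J'$, $S'$ and $\langle\ ,\ \rangle'$ refer to this frame, and $e'\in S'$ is the lifting of the given $\overline e$. The two frames give two systems of coordinates on the formal neighborhood of the diagonal. So there is $F\in\tA[[w]]^d$, equal to $Lw$ modulo terms of degree at least two, such that
\begin{equation}
\sum_\beta\frac{w^\beta}{\beta!}\,\partial'^\beta=\sum_\beta\frac{F(w)^\beta}{\beta!}\,\partial^\beta
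\end{equation}
as series of differential operators. We let them act on $M[1/t]$ through the integrable connection $\nabla/t$, and put $w=tz$. This gives
\begin{equation}\label{Change}
\sum_\alpha\frac{z^\alpha}{\alpha!}\,D'^\alpha m=\sum_\alpha\frac{\phi(z)^\alpha}{\alpha!}\,D^\alpha m,\qquad \phi(z)=\frac{F(tz)}{t}=Lz+t\psi(z),
\end{equation}
where $\psi$ is a polynomial modulo each $t^n$. We apply $s'$ to the coefficients of $L$, $\phi$ and $\psi$, so that $u=\phi(u')$. Define an $R_n$-linear map $\Phi:R_n[\xi']\to R_n[\xi]$ by
\begin{equation}
\Phi(P)=\Big(\exp\big(t\,\psi(\partial_{\xi'})\cdot\xi\big)P\Big)\Big|_{\xi'=L^{\top}\xi}.
\end{equation}
It sends the series $\exp(z\cdot\xi')$ to $\exp(\phi(z)\cdot\xi)$. Comparing coefficients in \eqref{Change}, we get $\langle P,m\rangle'_{s'}=\langle\Phi(P),m\rangle_{s'}$.

Modulo $t^n$, the map $\Phi$ is a differential operator of finite order, followed by a substitution which carries $J'$ to $J$. It therefore extends to $S'\to S$, and the last identity persists. By \eqref{Derivative-e},
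\begin{equation}
\Phi(e')=\exp\big(t\,\psi(u')\cdot\xi\big)\;e'(L^\top\xi).
\end{equation}
This element lifts $\overline e$, and its logarithm is $\phi(u')\cdot\xi=u\cdot\xi$. Hence $\Phi(e')=e$, and the two frames define the same $\tau(\overline e)$.
\end{proof}

\section{The Riemann--Hilbert correspondence}\label{Section-RH}

\subsection{}
On $\Sigma_{\proet}$, let $\cU\subset\hO^\times$ be the sheaf of sections $e$ such that $e-1$ is locally topologically nilpotent. Extracting $p^N$-th roots of $\exp(p^Nx)$ for large $N$, we obtain an exact sequence
\begin{equation}
1\to\mu_{p^\infty}\to\cU\xrightarrow{\log}\hO\to0 .
\end{equation}
For $W$ as in \ref{Lifts}, the object $\Sigma_W=\Sigma\times_XW$ of $\Sigma_{\proet}$ is quasi-compact and quasi-separated, and there is a continuous map $\overline S\to\hO(\Sigma_W)$. The cocycle $\lambda$ defines an $\hO$-torsor $\mathcal P$ on $\Sigma_{\proet}$. Each lift $s$ on $W$ gives a section $p_s\in\mathcal P(\Sigma_W)$, and $p_s-p_{s'}=\lambda(s,s')$.

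\begin{lem}\label{Torsor}
The torsor $\mathcal P$ is the push-out by $\log$ of a $\cU$-torsor $\mathcal Q$.
\end{lem}

\begin{proof}
As $\Sigma$ is proper, the primitive comparison theorem \cite[Theorem 3.17]{Sch13b} gives $H^1(\Sigma_{\proet},\hO)=H^1(\Sigma_{\proet},\bZ_p)\otimes_{\bZ_p}C$. Write the class of $\mathcal P$ as a finite sum $\sum c_j\eta_j$, with $c_j\in C$ and $\eta_j\in H^1(\Sigma_{\proet},\bZ_p)$. Since $C$ is algebraically closed, we can choose $\chi_j\in C$ with $|\chi_j-1|<1$ and $\log\chi_j=c_j$. We take for $\mathcal Q$ the product of the push-outs of the $\eta_j$ by the maps $\bZ_p\to\cU$, $a\mapsto\chi_j^a$.
\end{proof}

\begin{lem}\label{Branch-lifting}
Every $e\in\cU(\Sigma_W)$ with $\log e=\lambda(s,s')$ is the image of a unique branch for $(s,s')$.
\end{lem}

\begin{proof}
Write $W=\varprojlim W_i$ with $W_i$ affinoid and \'etale over $U$, and put $\lambda=\lambda(s,s')$. The rings $\cO(\Sigma_{W_i})$ together have dense image in $\overline S$. Choose $\lambda_0\in\cO(\Sigma_{W_i})$ such that $\lambda-\lambda_0$ is small. Multiplying by $\exp(\lambda_0-\lambda)$, we may replace $\lambda$ by $\lambda_0$. The sections of $\cU$ with logarithm $\lambda_0$ form the pull-back of an \'etale $\mu_{p^\infty}$-torsor on $\Sigma_{W_i}$. By \cite[Lemma 3.16]{Sch13a}, such a section over $\Sigma_W$ comes from some $\cO(\Sigma_{W_j})$, hence from $\overline S$.

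Let $x$ be the quotient of two branches with the same image. Every point of the Berkovich spectrum of $\overline S$ comes from a point of $\varprojlim|\Sigma_{W_i}|$, so $x-1$ has spectral radius zero. Therefore $x=\exp(\log x)=1$.
\end{proof}

\subsection{}\label{Functor}
We fix $\mathcal Q$ as in \ref{Torsor}. A \textit{marked lift} on $W$ is a pair $(s,q)$, where $s$ is a lift and $q\in\mathcal Q(\Sigma_W)$ maps to $p_s$. Any lift can be marked after an \'etale covering of $W$. Indeed, the markings form a $\mu_{p^\infty}$-torsor on $\Sigma_W$, which descends to some $\Sigma_{W_i}$. It splits over an \'etale covering of $W_i$, because finite morphisms have no higher direct images \cite[2.6.3]{Hub96}.

Let $M$ be a $t$-connection on $U\in X_{\et}$, supported on $\Sigma$. If $(s,q)$ and $(s',q')$ are marked lifts on $W$, then $q/q'$ defines a branch by \ref{Branch-lifting}. By the uniqueness in that lemma, these branches are multiplicative and compatible with restriction. By \ref{Taylor}, the isomorphisms $\tau(q/q')$ therefore glue the modules $s^*M$ into a $\bB$-local system $\bV(M)$ on $U$. The functor $\bV$ is $B$-linear and commutes with \'etale localization.

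If $\Sigma$ is the zero section, then $\lambda=0$. In this case we take $\mathcal Q=\cU$ and the markings $q=1$, so that $\bV(\tO,t\,d)=\bB$.

\subsection{}
Let $U$ be a chart. We lift the $T_i$ to $\tA$ and use the frame $\partial_i=T_i\,\partial/\partial T_i$. The \textit{standard lift} $s$ on $U_\infty$ is defined by $s(T_i)=[T_i^\flat]$. It identifies $\tA$ with a subring of $\bB(U_\infty)$, and $\tA\cap t^n\bB(U_\infty)=t^n\tA$ by \eqref{Decomposition}. An element $\gamma\in\Gamma=\bZ_p^d$ acts on this subring as $\exp(t\,\gamma\cdot\partial)$, so $u(\gamma s,s)=\gamma$.

We call the chart \textit{good} if the $\xi_i$ are small in $\cO(\Sigma_U)$ and $s$ has a marking $q$ with $\gamma q/q=\exp(\gamma\cdot\xi)$ for all $\gamma\in\Gamma$. Let $M$ be free on a good chart and supported on $\Sigma$. The $D_i$ are then small on $M/t$, hence on each $M/t^n$. By the definition of $\tau$,
\begin{equation}\label{Action}
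\bV(M)(U_\infty)=\bB(U_\infty)\otimes_{\tA}M,\qquad\gamma_i(b\otimes m)=\gamma_i(b)\otimes\exp(D_i)m .
\end{equation}

\begin{lem}\label{Good}
Every chart has an \'etale covering by good refinements.
\end{lem}

\begin{proof}
The standard lift of a refinement is the restriction of the standard lift. By \ref{Functor}, we may thus assume that $s$ has a marking $q$. On $U_m$, the group is $p^m\Gamma$ and the coordinates are $p^m\xi_i$, so we may also assume that the $\xi_i$ are small. Then $(\gamma q/q)\exp(-\gamma\cdot\xi)$ is a section of $\mu_{p^\infty}$ over $\Sigma_{U_\infty}\times\Gamma$. It is locally constant and equal to $1$ for $\gamma=0$. By quasi-compactness, it equals $1$ on $\Sigma_{U_\infty}\times p^m\Gamma$ for large $m$, and then $U_m$ is good.
\end{proof}

\begin{thm}\label{RH}
The functor $\bV$ is an equivalence from the category of $t$-connections on $X$ supported on $\Sigma$ to the category of $\bB$-local systems on $X$ supported on $\Sigma$. It preserves ranks and spectral varieties.
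\end{thm}

\begin{proof}
The last assertion follows from \ref{Good}, \eqref{Action} and \ref{Sen}(b). Both categories are the global sections of stacks on $X_{\et}$. It is therefore enough to prove that $\bV$ is locally fully faithful and locally essentially surjective.

Let $M$ and $M'$ be free on a good chart, and put $H=\Hom_{\tA}(M,M')$. By \eqref{Action}, the morphisms $\bV(M)\to\bV(M')$ are the $\Gamma$-invariants of $\bB(U_\infty)\otimes_{\tA}H$. Here $\gamma_i$ acts on $H$ as the exponential of the operator $D_i$ of $H$, which is small modulo each $t^n$. The $t$-adic graded pieces of $(\bB(U_\infty)\otimes_{\tA}H)/H$ are isomorphic to $(H/t)\otimes_A(R/A)$, which has no invariants by \ref{Acyclic}. So all invariants lie in $H$. Taking logarithms, we see that they are the horizontal elements. This proves full faithfulness.

Let $\bM$ be a $\bB$-local system supported on $\Sigma$. By \ref{Sen}(a) and \ref{Good}, we can work on a good chart with $(\bM/t)|_{U_\infty}=N\otimes_A\hO$. As $\hO$ is acyclic on $U_\infty$, a basis of $N$ lifts to a basis of $\bM|_{U_\infty}$. Let $G_i$ be the matrix of $\gamma_i$ in this basis. We show that, after a change of basis congruent to the identity modulo $t$, the $G_i$ have entries in $\tA$.

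Suppose that this holds modulo $t^n$, as it does for $n=1$. Write
\begin{equation}
G_i\equiv(1+t^nH_i)\,G_i^0\pmod{t^{n+1}},
\end{equation}
where $G_i^0$ has entries in $\tA$ and $H_i\in\End_A(N)\otimes_AR$. The relations $G_i\gamma_i(G_j)=G_j\gamma_j(G_i)$ give
\begin{equation}
(\gamma_i-1)H_j-(\gamma_j-1)H_i\in\End_A(N),
\end{equation}
for the diagonal action on $\End_A(N)\otimes_AR$. By \ref{Acyclic}, there is $Y\in\End_A(N)\otimes_AR$ with $H_i+(\gamma_i-1)Y\in\End_A(N)$ for all $i$. Changing the basis by $1+t^n\widetilde Y$, where $\widetilde Y$ lifts $Y$, gives the claim modulo $t^{n+1}$. These changes converge $t$-adically.

Let $M$ be the $\tA$-span of the resulting basis. It is stable under the $\gamma_i$, and $\gamma_i-1$ is small on each $M/t^n$. The operators $D_i=\log\gamma_i$ commute. Differentiating
\begin{equation}
\gamma_i^a(fm)=\exp(at\partial_i)(f)\,\gamma_i^a(m)
\end{equation}
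at $a=0$ shows that they define a $t$-connection. It is supported on $\Sigma$ by \ref{Sen}(b). By \eqref{Action}, $\bV(M)$ and $\bM$ are $\Gamma$-equivariantly isomorphic on $U_\infty$, hence isomorphic on $U$.
\end{proof}

\begin{cor}\label{BdR-constant}
Assume that $X$ is simply connected, and let $\bM$ be a $\bB$-local system of rank $r\geq1$ on $X$. Then its spectral variety is the zero section, and $\bM[1/t]\cong\bB[1/t]^r$.
\end{cor}

\begin{proof}
Take for $\Sigma$ the spectral variety of $\bM$. By \ref{RH} and \ref{Lift}, we have $\bM=\bV(M)$ for an algebraic $t$-connection $M$ on $\cX$. The geometric generic fiber of $\cX$ is obtained from $X$ by a field extension, so it is simply connected. By \cite{Gro70}, the integrable connection $(M[1/t],\nabla/t)$ is trivial over an algebraic closure of $B[1/t]$. It is then trivial over $B[1/t]$, because horizontal sections commute with field extensions. We thus have, for some $k$,
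\begin{equation}\label{Sandwich}
t^k\cO_{\cX}^r\subset M\subset t^{-k}\cO_{\cX}^r,\qquad\nabla=t\,d .
\end{equation}
It follows that $D^\alpha M\subset t^{|\alpha|-k}\cO_{\cX}^r\subset tM$ for $|\alpha|>2k$. The Higgs field of $M/t$ is therefore nilpotent, and $\Sigma$ is the zero section. Now $\bV(\tO,t\,d)=\bB$ by \ref{Functor}, and we conclude by applying $\bV$ to \eqref{Sandwich}.
\end{proof}

\section{Sections over the other untilts}\label{Section-Untilts}

\subsection{}\label{Curve}
We recall some properties of the Fargues--Fontaine curve \cite{FF18, KL15, SW20}. For an affinoid perfectoid $W$ over $C$, let $Y_W$ be the locus $p[p^\flat]\neq0$ in $\Spa A_{\inf}(W)$ and $\FF_W=Y_W/\varphi^{\bZ}$. We normalize the radius on $Y_W$ so that the untilt $W$ has radius $1$ and $\varphi$ multiplies radii by $p$. For a closed interval $K\subset(0,\infty)$ with rational endpoints, $\bB_K(W)$ is the ring of functions on the part of $Y_W$ with radius in $K$. This defines a sheaf $\bB_K$ on $X_{\proet}$.

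The ring $B_K=\bB_K(\Spa C)$ is a principal ideal domain which is not a field. Its maximal ideals $y$ correspond to untilts $C_y$ of $C^\flat$. A generator of $y$ is a nonzerodivisor on $\bB_K$. The quotient is the sheaf $\cO_y$ whose value on $W$ is the untilt of $\hO(W)^\flat$ over $C_y$. We normalize absolute values on all untilts by that of $C^\flat$.

We fix a rational number $a$ with $1/p<a<1$, and put $K_0=[a,pa]$. From now on, $K$ is one of the intervals $K_0$, $[a,a]$ and $[pa,pa]$. The element $t$ generates the maximal ideal $\infty$ of $B_{K_0}$, and is a unit in the other two rings. We have $\bB_{K_0}/t^n=\bB/t^n$. A vector bundle on $\FF_W$ amounts to a finite projective $\bB_{K_0}(W)$-module with a $\varphi$-semilinear identification of its restrictions to the two ends of $K_0$.

\begin{lem}\label{Locally-constant}
Let $y\neq\infty$ be a maximal ideal of $B_K$, $U\subset X$ a nonempty open subset and $h\in\cO_y(U)$. Then $h$ equals an element of $C_y$ on some nonempty open subset of $U$.
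\end{lem}

\begin{proof}
As $X$ is smooth, we may assume that $U$ is a closed polydisc centered at $1$ in $\bT$. The untilt of $\bT_\infty^\flat$ over $C_y$ is $\Spa C_y\langle T^{\pm1/p^\infty}\rangle$. We regard $h$ as a $\Gamma$-invariant function on its open subset $U_{\infty,y}$ corresponding to $U_\infty$. The action is
\begin{equation}
\gamma(T^\alpha)=q^{\gamma\cdot\alpha}\,T^\alpha,
\end{equation}
where $q^c\in C_y$ is the image of $[\epsilon^c]$. Since $y\neq\infty$, we have $\log q=t(y)\neq0$.

The point where all $T^\alpha$ equal $1$ has a neighborhood $V_\infty\subset U_{\infty,y}$ which is the inverse image of a closed polydisc $V$ centered at $1$ in $\Spa C_y\langle T^{\pm1/p^m}\rangle$. By \eqref{Decomposition} over $C_y$, we can write on $V_\infty$
\begin{equation}
h=\sum_\alpha h_\alpha T^\alpha,\qquad h_\alpha\in\cO(V),\quad\alpha\in(\bZ[1/p]\cap[0,p^{-m}))^d .
\end{equation}
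An open subgroup of $\Gamma$ preserves $V$, and hence fixes each term. Differentiating the identity $h_\alpha(q^\gamma T)\,q^{\gamma\cdot\alpha}=h_\alpha(T)$ at $\gamma=0$ and dividing by $\log q$, we find
\begin{equation}
T_i\frac{\partial h_\alpha}{\partial T_i}+\alpha_ih_\alpha=0\qquad(1\leq i\leq d).
\end{equation}
So $h_\alpha$ is a constant multiple of the binomial series $\prod_i(1+x_i)^{-p^m\alpha_i}$, where $x_i=T_i^{1/p^m}-1$. For $|c|>1$, the series $(1+x)^c$ has radius of convergence $\rho/|c|$. Hence only finitely many $h_\alpha$ are nonzero. Each $h_\alpha T^\alpha$ has a constant $p^N$-th power for large $N$, so it is locally constant. Thus $h$ is constant on a nonempty open subset of $U_\infty$, and so on its image in $U$, which is open.
\end{proof}

\begin{prop}\label{Identity}
Let $\bL$ be a $\bQ_p$-local system on $X$ and $y$ a maximal ideal of $B_K$. A section $\sigma\in H^0(X,\bL\otimes\cO_y)$ which vanishes on a nonempty open subset of $X$ is zero.
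\end{prop}

\begin{proof}
A function on a perfectoid space which vanishes at every point is zero. So, if $\sigma\neq0$, the open set where $\sigma$ does not vanish is nonempty and contains a classical point. We join it by an irreducible curve to a classical point near which $\sigma$ vanishes, and pull back to the normalization. We may thus assume that $X$ is a curve, and we work on its Berkovich space.

Every point has an affinoid neighborhood $V$ on which $\bL$ contains a $\bZ_p$-lattice. The lattice defines a norm, and we put $v=\log\|\sigma\|$. Choose a pro-finite \'etale cover $W=\varprojlim V_j$ of $V$ which is affinoid perfectoid and trivializes the lattice \cite[Lemma 10.1.6]{SW20}. On $W$, we have $\sigma=(f_1,\dots,f_r)$ with $f_i\in\cO_y(W)$.

Let $c>0$. By the approximation lemma \cite[Corollary 6.7]{Sch12}, there are $g_i\in\hO(W)^\flat$ such that
\begin{equation}
\max(\log|f_i|,-c)=\max(\log|g_i|,-c)
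\end{equation}
on $W$. We can replace $g_i$ in this identity by its image $g_i^\sharp\in\hO(W)$, and then by a close approximation $g_i'\in\cO(V_j)$. Let $b_{ik}\in\cO(V)$ be the $k$-th coefficient of the characteristic polynomial of $g_i'$. Taking the maximum over the fibers of $V_j\to V$, we get
\begin{equation}
\max(v,-c)=\max\Big(-c,\ \max_{i,k}\tfrac1k\log|b_{ik}|\Big).
\end{equation}
This function is subharmonic on the interior of $V$. On a connected smooth curve, a decreasing limit of subharmonic functions is either identically $-\infty$ or subharmonic, and a subharmonic function is finite at the points of type $2$, which are dense \cite[Chapter 3]{Thu05}. Letting $c\to\infty$, we see that on each component of the interior of $V$, the section $\sigma$ vanishes either identically or on no nonempty open subset.

The set of points near which $\sigma$ vanishes is therefore open and closed. It is nonempty and $X$ is connected, so $\sigma$ vanishes everywhere, a contradiction.
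\end{proof}

\begin{cor}\label{Independent}
Let $\bL$ be a $\bQ_p$-local system of rank $r$ on $X$ and $y\neq\infty$. If $\sigma_1,\dots,\sigma_r\in H^0(X,\bL\otimes\cO_y)$ are linearly independent over $C_y$, then $\sigma_1\wedge\dots\wedge\sigma_r\neq0$.
\end{cor}

\begin{proof}
Otherwise, the largest rank $k$ of the family at a point is less than $r$. After renumbering, $\sigma_1,\dots,\sigma_k$ are pointwise independent on a nonempty open subset $U$. By Cramer's rule, $\sigma_{k+1}=\sum_{i\leq k}h_i\sigma_i$ on $U$ for unique $h_i\in\cO_y(U)$. By \ref{Locally-constant}, we can shrink $U$ so that the $h_i$ are constants. By \ref{Identity}, the relation then holds on $X$, contrary to the hypothesis.
\end{proof}

\section{Local systems on a simply connected variety}\label{Section-Main}

\subsection{}\label{Finiteness}
Let $\bL$ be a $\bQ_p$-local system on $X$. It defines a vector bundle $\bL\otimes\cO$ on $\FF_W$, functorially in the affinoid perfectoid $W\in X_{\proet}$. As $X$ is smooth and proper, the direct image of this family is a perfect complex on $\FF$, by a theorem of Ansch\"utz, Le Bras and Mann \cite{ALBM24}. We use it in the following form: \textit{$R\Gamma(X_{\proet},\bL\otimes\bB_K)$ is a perfect complex of $B_K$-modules.}

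In particular, $N_K(\bL)=H^0(X,\bL\otimes\bB_K)$ is a finite $B_K$-module. It is torsion free, hence free. For every maximal ideal $y$, the long exact sequence of cohomology gives an injection
\begin{equation}\label{Injection}
N_K(\bL)/yN_K(\bL)\hookrightarrow H^0(X,\bL\otimes\cO_y).
\end{equation}
For a perfect complex over $B_{K_0}$, derived $t$-adic completion is the flat base change to $B$. Hence
\begin{equation}\label{Completion}
N_{K_0}(\bL)\otimes_{B_{K_0}}B=H^0(X,\bL\otimes\bB).
\end{equation}

\begin{lem}\label{Constants}
We have $H^0(X,\bB_K)=B_K$.
\end{lem}

\begin{proof}
For every $y$, we have $H^0(X,\cO_y)=C_y$. This is \ref{Sites} for $y=\infty$, and follows from \ref{Locally-constant} and \ref{Identity} otherwise. By \eqref{Injection}, the element $1$ generates the finite free module $N_K(\bQ_p)$ modulo every maximal ideal.
\end{proof}

\begin{thm}\label{Main}
Assume that $X$ is simply connected, and let $\bL$ be a $\bQ_p$-local system on $X$. There exist a vector bundle $\cE$ on $\FF$, with completed stalk $H^0(X,\bL\otimes\bB)$ at $\infty$, and morphisms
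\begin{equation}
\ev:\cE|_{\FF_W}\to\bL\otimes\cO,
\end{equation}
functorial in $W\in X_{\proet}$, which are isomorphisms away from $\infty$. They define a morphism $X^\diamond\to\Gr_{\cE}^{\rm adm}$ along which the universal local system pulls back to $\bL$.
\end{thm}

\begin{proof}
Let $r$ be the rank of $\bL$ and $N=N_{K_0}(\bL)$. By \ref{BdR-constant} and \eqref{Completion}, $N$ is free of rank $r$, and the evaluation map
\begin{equation}\label{Evaluation}
N\otimes_{B_{K_0}}\bB_{K_0}\to\bL\otimes\bB_{K_0}
\end{equation}
becomes an isomorphism over $\bB[1/t]$.

The finite \'etale covers of $X$ are algebraic, hence split, and the open subgroups of finite index in $\bQ_p^\times$ have trivial intersection. So $\det\bL$ is constant. By \ref{Constants}, the determinant of \eqref{Evaluation} is then a nonzero element $\delta$ of $B_{K_0}$. If $y\neq\infty$, a basis of $N$ gives $C_y$-linearly independent sections of $\bL\otimes\cO_y$ by \eqref{Injection}. By \ref{Independent}, we get $\delta\notin y$. Thus $\delta$ is a unit times a power of $t$.

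It follows that \eqref{Evaluation} is an isomorphism after inverting $t$. If $K$ is one of the two ends of $K_0$, taking global sections and using \ref{Constants} gives
\begin{equation}
N\otimes_{B_{K_0}}B_K=H^0(X,\bL\otimes\bB_K).
\end{equation}
Frobenius identifies the right-hand sides for the two ends. This turns $N$ into a vector bundle $\cE$ on $\FF$, and \eqref{Evaluation} into the required morphism. The last assertion is the definition of $\Gr_{\cE}^{\rm adm}$ and of its universal local system.
\end{proof}

\subsection{}
Let $\bB_e(W)$ be the ring of functions on $\FF_W$ with poles along $\infty$, and $B_e=\bB_e(\Spa C)$, a principal ideal domain \cite{FF18}. From now on, $\bV$ is the functor attached to the zero section.

A \textit{period datum} on $X$ is a pair $(N,M)$, where $N$ is a finite free $B_e$-module and $M$ is a vector bundle on $\cX$ with an identification
\begin{equation}
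M[1/t]=N\otimes_{B_e}\cO_{\cX}[1/t]
\end{equation}
such that $t\,d(M)\subset M\otimes\Omega^1_{\cX/B}$. Morphisms are the $B_e$-linear maps which respect $M$. We then have $\bV(M)[1/t]=N\otimes_{B_e}\bB[1/t]$. So $N\otimes_{B_e}\bB_e$ and $\bV(M)$ glue, by the Beauville--Laszlo lemma, to a vector bundle on each $\FF_W$. We call the datum \textit{admissible} if this bundle is trivial at every geometric point of $X$.

\begin{cor}\label{Classification}
If $X$ is simply connected, the category of $\bQ_p$-local systems on $X$ is equivalent to the category of admissible period data on $X$.
\end{cor}

\begin{proof}
By \cite{KL15}, the functor $\bL\mapsto\bL\otimes\cO$ is an equivalence between $\bQ_p$-local systems and families of vector bundles on the $\FF_W$ which are trivial at every geometric point. So an admissible datum defines a local system. A morphism between two such local systems is a compatible pair of morphisms over $\bB_e$ and over $\bB$. By \ref{Constants} and the quasi-compactness of $X$, we have $H^0(X,\bB_e)=B_e$. Together with \ref{RH}, this shows that the functor is fully faithful.

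Given $\bL$, let $N$ be the module of sections of the bundle $\cE$ of \ref{Main} with poles at $\infty$, so that $\bL\otimes\bB_e=N\otimes_{B_e}\bB_e$. By \ref{BdR-constant} and \ref{RH}, we have $\bL\otimes\bB=\bV(M)$ for a $t$-connection $M$. Clearing a power of $t$ and using the full faithfulness of $\bV$, we see that the isomorphism $\bV(M)[1/t]=N\otimes_{B_e}\bB[1/t]$ comes from a horizontal isomorphism $M[1/t]=N\otimes_{B_e}\cO_{\cX}[1/t]$. Then $(N,M)$ is an admissible datum which defines $\bL$.
\end{proof}

\begin{cor}\label{Rank-two}
Assume that $X$ is simply connected, and let $\bL$ be a non-constant $\bQ_p$-local system of rank two on $X$. Then $\bL\cong f^*\bL_{\rm GH}$ for a non-constant morphism $f:X\to\bP^1_C$.
\end{cor}

\begin{proof}
Let $\cE$ be as in \ref{Main}, $E$ its completed stalk at $\infty$, and $\bL\otimes\bB=\bV(M)$. By \ref{RH}, $E$ is the module of horizontal sections of $M$. The determinant of the inclusion $E\otimes_B\cO_{\cX}\subset M$ is a unit times $t^k$. We have $k\geq1$, for otherwise $\cE$ would be trivial and $\bL$ constant.

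We first show that $k=1$. The map $E/t\to H^0(X,M/t)$ is injective, so $(E/t)\otimes_C\cO_X\to M/t$ has generic rank one. Hence, for a suitable basis $e_1,e_2$ of $E$, the stalk of $M$ at the generic point $\eta$ of $X$ has a basis
\begin{equation}
e_2,\quad t^{-k}(e_1+ge_2),\qquad g\in\cO_{\cX,\eta}.
\end{equation}
By the same injectivity, the rational function $g\bmod t$ is not constant. So there is a $B$-derivation $\partial$ of $\cO_{\cX,\eta}$ such that $\partial g$ is a unit. Applying $t\partial$ to the second basis vector, we get $t^{1-k}e_2\in M_\eta$, whence $k=1$.

At every point of $X$, the element $t$ is not in the square of the maximal ideal of the local ring of $\cX$. So the matrix of $E\otimes_B\cO_{\cX}\subset M$ locally has a unit entry. It follows that $tM\subset E\otimes_B\cO_{\cX}$ is the inverse image of a line subbundle of $(E/t)\otimes_C\cO_X$. This subbundle defines a morphism $f:X\to\bP^1_C$, given generically by $g\bmod t$, hence non-constant and surjective. Applying $\bV$, we see that
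\begin{equation}
\cE\subset\bL\otimes\cO\subset\cE(\infty)
\end{equation}
is the pull-back by $f$ of the family of all bundles containing $\cE$ with colength one at $\infty$. As $f$ is surjective, all these bundles are trivial, and $\deg\cE=-1$.

By the classification of vector bundles on $\FF$ \cite{FF18}, either $\cE\cong\cO(-1/2)$, or $\cE\cong\cO(i)\oplus\cO(-1-i)$ with $i\geq0$. In the second case, the family contains $\cO(i+1)\oplus\cO(-1-i)$, which is not trivial. Therefore $\cE(\infty)\cong\cO(1/2)$, and $\bL\cong f^*\bL_{\rm GH}$ by \ref{Period}.
\end{proof}

\begin{thebibliography}{LMNQ24}

\bibitem[AGT16]{AGT16} {\sc A. Abbes, M. Gros, T. Tsuji}, The $p$-adic Simpson correspondence, Ann. of Math. Studies {\bf 193} (2016).

\bibitem[ALBM24]{ALBM24} {\sc J. Ansch\"utz, A.-C. Le Bras, L. Mann}, A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve, Preprint arXiv:2412.20968 (2024).

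\bibitem[BMS18]{BMS18} {\sc B. Bhatt, M. Morrow, P. Scholze}, Integral $p$-adic Hodge theory, Publ. Math. IH\'ES {\bf 128} (2018), 219--397.

\bibitem[deJ95]{deJ95} {\sc A. J. de Jong}, \'Etale fundamental groups of non-Archimedean analytic spaces, Compositio Math. {\bf 97} (1995), 89--118.

\bibitem[Fal05]{Fal05} {\sc G. Faltings}, A $p$-adic Simpson correspondence, Adv. Math. {\bf 198} (2005), 847--862.

\bibitem[FF18]{FF18} {\sc L. Fargues, J.-M. Fontaine}, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, Ast\'erisque {\bf 406} (2018).

\bibitem[GH94]{GH94} {\sc B. H. Gross, M. J. Hopkins}, Equivariant vector bundles on the Lubin--Tate moduli space, Contemp. Math. {\bf 158} (1994), 23--88.

\bibitem[Gro70]{Gro70} {\sc A. Grothendieck}, Repr\'esentations lin\'eaires et compactification profinie des groupes discrets, Manuscripta Math. {\bf 2} (1970), 375--396.

\bibitem[Heu25]{Heu25} {\sc B. Heuer}, A $p$-adic Simpson correspondence for smooth proper rigid varieties, Invent. Math. {\bf 240} (2025).

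\bibitem[Hub96]{Hub96} {\sc R. Huber}, \'Etale cohomology of rigid analytic varieties and adic spaces, Aspects of Math. {\bf E30}, Vieweg (1996).

\bibitem[KL15]{KL15} {\sc K. S. Kedlaya, R. Liu}, Relative $p$-adic Hodge theory: foundations, Ast\'erisque {\bf 371} (2015).

\bibitem[LMNQ24]{LMNQ24} {\sc Y. Liu, C. Ma, X. Nie, X. Qu}, A stacky $p$-adic Riemann--Hilbert correspondence on Hitchin-small locus, Preprint (2024).

\bibitem[LZ17]{LZ17} {\sc R. Liu, X. Zhu}, Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems, Invent. Math. {\bf 207} (2017), 291--343.

\bibitem[Rod22]{Rod22} {\sc J. E. Rodr\'iguez Camargo}, Geometric Sen theory over rigid spaces, Preprint arXiv:2205.02016 (2022).

\bibitem[Sch12]{Sch12} {\sc P. Scholze}, Perfectoid spaces, Publ. Math. IH\'ES {\bf 116} (2012), 245--313.

\bibitem[Sch13a]{Sch13a} {\sc P. Scholze}, $p$-adic Hodge theory for rigid-analytic varieties, Forum Math. Pi {\bf 1} (2013), e1; corrigendum, {\bf 4} (2016), e6.

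\bibitem[Sch13b]{Sch13b} {\sc P. Scholze}, Perfectoid spaces: a survey, in \textit{Current Developments in Mathematics 2012}, International Press (2013), 193--227.

\bibitem[SW13]{SW13} {\sc P. Scholze, J. Weinstein}, Moduli of $p$-divisible groups, Camb. J. Math. {\bf 1} (2013), 145--237.

\bibitem[SW20]{SW20} {\sc P. Scholze, J. Weinstein}, Berkeley lectures on $p$-adic geometry, Ann. of Math. Studies {\bf 207} (2020).

\bibitem[Thu05]{Thu05} {\sc A. Thuillier}, Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov, Th\`ese, Universit\'e de Rennes 1 (2005).

\end{thebibliography}
\end{document}
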